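\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\pr}[1]{\mathbb{P}\left[ #1 \right]}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\vc}{\textsc{Vertex Cover}}
\newcommand{\opt}{\mathrm{OPT}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Growing a Maximal Independent Set in a Correlated Order Produces a $\big(2-\Omega(\sqrt{\log\log n/\log n})\big)$-approximate Vertex Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a randomized algorithm that approximates minimum weighted vertex cover within a factor $2-\Omega(\sqrt{\log\log n/\log n})$ on graphs with $n$ nodes and $m$ edges. This improves the factor $2-\Omega(1/\sqrt{\log n})$ of Karakostas and matches the known integrality gap of the semidefinite relaxation with triangle inequalities. Like the 2-approximation of Veldt, the algorithm grows a maximal independent set in a random order and returns its complement. Our order comes from a new score that is built from Gaussian projections along short walks and has an elementary analysis. We then show that no semidefinite programming solver is needed. A factor of the same form can be reached in $O((m+n)n^{\eta})$ time for every fixed $\eta>0$, and the factor of Karakostas can be beaten in almost-linear time. Finally, we obtain a $(2-\Omega(1/r))$-approximation in time $\exp(O(n/r^{r^2}))n^{O(1)}$, where the previous bound was $\exp(n/2^{r^2})n^{O(1)}$.
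\end{abstract}

\section{Introduction}
The \vc{} problem asks for a minimum weight set of nodes that touches every edge of a graph. Linear-time 2-approximations have been known for over forty years~\cite{bye81}. Veldt~\cite{veldt} added an especially simple way to reach the same factor: visit the nodes in a weighted random order, greedily grow a maximal independent set, and return all other nodes. No constant factor below 2 is possible in polynomial time under the unique games conjecture~\cite{kr}, and a recent preprint reports that this task is NP-hard~\cite{openai}. Algorithms for general graphs are therefore compared by the vanishing amount that they save over 2. Savings of order $\log\log n/\log n$ were obtained in 1985~\cite{bye85,ms}. In 2004, Karakostas~\cite{karakostas} raised this to $1/\sqrt{\log n}$ using a semidefinite program (SDP), and to our knowledge that has remained the best bound. Hatami, Magen, and Markakis~\cite{hmm} showed that the savings obtainable from this SDP are $O(\sqrt{\log\log n/\log n})$.

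This paper closes the gap between the last two bounds. We show that growing a maximal independent set in a suitably \emph{correlated} random order gives an expected approximation factor of
\[
2-\Omega\left(\sqrt{\frac{\log\log n}{\log n}}\right)
\]
for weighted \vc{} (Theorem~\ref{thm:sdp}). The order is defined by a score. Each node holds a unit vector, all vectors are projected onto one random direction, and each node compares the most extreme projections that it can reach by short walks. The scores of adjacent nodes never have a positive sum, so the nodes with positive score are independent. A one-dimensional Gaussian argument shows that there are many of them. This takes the place of the structure theorem of Arora, Rao, and Vazirani~\cite{arv}, on which the previous bound depends.

The main appeal of greedy independent set methods is their speed, and most of it can be kept. We give a primal-dual algorithm with factor $2-\Omega(\sqrt{\eta\log\log n/\log n})$ that runs in $O((m+n)n^\eta)$ time for any fixed $\eta\in(0,1]$ (Theorem~\ref{thm:fast} and Corollary~\ref{cor:fast}). It either finds vectors to which our score applies, or finds modified node weights for which Veldt's algorithm itself does better than 2. Finally, we use the same score to improve the tradeoff between approximation factor and exponential runtime due to Manurangsi and Trevisan~\cite{mt} (Corollary~\ref{cor:exp}).

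\section{Background and Related Work}
Throughout, $G=(V,E)$ is an undirected graph with $n$ nodes, $m$ edges, and node weights $w_v>0$. (Nodes of weight zero can be placed in the cover beforehand.) We write $N(v)$ for the neighborhood of $v$, $G[U]$ for the subgraph induced by $U$, $w(U)=\sum_{v\in U}w_v$, and $\opt$ for the minimum weight of a vertex cover. Logarithms are natural unless a base is shown, and $n$ is assumed to exceed a large absolute constant. We make no attempt to optimize constants. Runtimes count arithmetic operations and random samples at unit cost, and as is customary we treat SDPs as being solved exactly.

Let $\Psi(\lambda)$ be the probability that a standard normal variable exceeds $\lambda\geq 0$. Then $\Psi(\lambda)\leq e^{-\lambda^2/2}$, and $\Psi(\lambda)=e^{-(1/2+o(1))\lambda^2}$ as $\lambda\to\infty$. A standard Gaussian vector $g\in\mathbb{R}^d$ satisfies
\begin{equation}
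\label{eq:chi}
\pr{\|g\|^2>s}\leq 2^{d/2}e^{-s/4} \qquad\text{and}\qquad \pr{\|g\|^2<d/2}\leq 8/d,
\end{equation}
by Markov's inequality for $e^{\|g\|^2/4}$ and by Chebyshev's inequality.

\subsection{Approximation Algorithms for Vertex Cover}
The linear programming (LP) relaxation of \vc{} minimizes $\sum_v w_vx_v$ over $x\geq 0$, subject to $x_u+x_v\geq 1$ for $(u,v)\in E$. Nemhauser and Trotter~\cite{nt} showed that it has an optimal solution with values in $\{0,\frac12,1\}$. Bar-Yehuda and Even~\cite{bye85} combined this with the local-ratio technique, subtracting weight along short odd cycles, to obtain the factor $2-\Omega(\log\log n/\log n)$. Better factors come from SDPs. We use the following relaxation, proposed by Kleinberg and Goemans~\cite{kg}:
\begin{equation}
\label{eq:sdp}
\begin{array}{lll}
\min & \displaystyle{\sum_{v\in V}} w_v\,\frac{1+\ip{y_0}{y_v}}{2} &\\
\text{s.t.} & \ip{y_0-y_u}{y_0-y_v}=0 & \text{for $(u,v)\in E$}\\
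& \|y_i-y_k\|^2\leq\|y_i-y_j\|^2+\|y_j-y_k\|^2 & \text{for $i,j,k\in V\cup\{0\}$}\\
& \|y_i\|=1 & \text{for $i\in V\cup\{0\}$.}
\end{array}
\end{equation}
A cover is encoded by setting $y_v=y_0$ on its nodes and $y_v=-y_0$ elsewhere. Building on a construction of Charikar~\cite{charikar}, Hatami et al.~\cite{hmm} proved that the integrality gap of~\eqref{eq:sdp} is at least $2-O(\sqrt{\log\log n/\log n})$, even when further valid inequalities are added.

Halperin~\cite{halperin} and Karakostas~\cite{karakostas} round such programs in two steps, and we follow their plan. Nodes whose value $(1+\ip{y_0}{y_v})/2$ is far from $1/2$ are decided by thresholding, and a large independent set is then sought among the rest. Halperin's factor is $2-(2-o(1))\log\log\Delta/\log\Delta$ for maximum degree $\Delta$, which remains better than ours when $\Delta$ is small.

\subsection{Growing Maximal Independent Sets}
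Given an ordering $\pi$ of $V$, the procedure $\textsc{GreedyCover}(G,\pi)$ visits the nodes in that order, adds a node to a set $\mathcal{I}$ if it has no neighbor there, and returns $\mathcal{C}=V\setminus\mathcal{I}$. This takes $O(m+n)$ time, and $\mathcal{I}$ is a maximal independent set. If $\pi$ begins with an independent set, then $\mathcal{C}$ is disjoint from that set. Veldt's algorithm $\textsc{NeighborCover}(G,w)$ runs this procedure on an ordering formed by sampling nodes without replacement, with probability proportional to weight.

\begin{theorem}[Veldt~\cite{veldt}]
\label{thm:veldt}
$\textsc{NeighborCover}(G,w)$ runs in $O(m+n\log n)$ time and returns a vertex cover whose expected weight is at most twice the minimum.
\end{theorem}

Stars show that the factor 2 cannot be lowered for this ordering. All of our algorithms also end with a call to \textsc{GreedyCover}, and differ only in how they choose $\pi$.

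\subsection{Well-Separated Sets and Primal-Dual Methods}
The structure theorem of~\cite{arv,lee} takes $n$ well-spread unit vectors that satisfy the triangle inequalities in~\eqref{eq:sdp}, and finds two subsets of linear size at squared distance $\Omega(1/\sqrt{\log n})$. Chang, Naor, and Ren~\cite{cnr} proved a strong refinement, which includes a Gaussian tradeoff between the size of the sets and their distance. That tradeoff offers another route to the integrality gap bound in Corollary~\ref{cor:gap}, although we have not seen this consequence recorded. We use neither theorem.

Two features of our score have precedents in work on the structure theorem. Arora, Lee, and Sachdeva~\cite{als} point out that its proof needs the triangle inequalities only along short paths. The proof in the notes of Barak and Steurer~\cite{bs} tracks the expected maximum of a Gaussian projection over $k$-step neighborhoods. In that proof the maxima are a tool for analyzing a matching-based algorithm, while here they define the output.

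Our fast algorithm uses the matrix multiplicative weights framework of Arora and Kale~\cite{ak}. Its tradeoff has the same shape as Sherman's $O(\sqrt{\log n/\eta})$-approximation for sparsest cut using $n^\eta\log^{O(1)}n$ maximum flows~\cite{sherman}. Sherman obtains this by chaining matchings along correlated directions. We instead project to a low-dimensional space and pack walks greedily.

\section{The Walk Score Algorithm for Vertex Cover}
We first define the score for any graph whose nodes carry unit vectors, and then apply it to a solution of~\eqref{eq:sdp}.

\subsection{Scoring Nodes by Short Walks}
Let $H$ be a graph with a unit vector $y_v\in\mathbb{R}^d$ at each node. Walks may repeat nodes and edges. For $k\geq 0$, define
\[
Y_k(v)=\{(-1)^j y_u \colon \text{$H$ has a walk of length $j\leq k$ from $v$ to $u$}\}.
\]
We call the vectors \emph{$K$-coherent} on $H$ if $\|z-y_v\|\leq 1$, or equivalently $\ip{z}{y_v}\geq 1/2$, for every node $v$ and every $z\in Y_K(v)$. For example, if $H$ is bipartite and its two sides carry opposite vectors, then $Y_K(v)=\{y_v\}$ for all $K$.

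For $g\in\mathbb{R}^d$, let $F_k(v,g)=\max_{z\in Y_k(v)}\ip{g}{z}$. With neighborhoods taken in $H$, these values satisfy
\begin{equation}
\label{eq:rec}
F_0(v,g)=\ip{g}{y_v},\qquad F_{k+1}(v,g)=\max\Big\{\ip{g}{y_v},\ \max_{u\in N(v)}F_k(u,-g)\Big\}.
\end{equation}
The \emph{walk score} of $v$ is
\begin{equation}
\label{eq:score}
s(v)=\sum_{k=0}^{K-1}\big(F_k(v,g)-F_{k+1}(v,-g)\big),
\end{equation}
where one standard Gaussian vector $g$ is shared by all nodes. By~\eqref{eq:rec}, all scores can be computed in $O(dn+K(m+n))$ time.

\begin{lemma}
\label{lem:score}
The set $J=\{v\colon s(v)>0\}$ is always independent in $H$. If the vectors are $K$-coherent on $H$, then for every node $v$ and every $\lambda>0$,
\[
\pr{v\in J}\geq\Psi(\lambda)-\min\left\{|Y_K(v)|\,e^{-\lambda^2K^2/2},\ 2^{d/2}e^{-\lambda^2K^2/4}\right\}.
\]
\end{lemma}
\begin{proof}
For an edge $(u,v)$, the recurrence~\eqref{eq:rec} gives $F_k(u,g)\leq F_{k+1}(v,-g)$ and $F_k(v,g)\leq F_{k+1}(u,-g)$. Summing over $k$ shows that $s(u)+s(v)\leq 0$, so $J$ is independent. Now fix $v$ and write $s(v)=Z(g)-Q(g)$, where
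\[
Z(g)=\sum_{k=0}^{K-1}\big(F_k(v,g)-F_k(v,-g)\big),\qquad Q(g)=F_K(v,-g)-F_0(v,-g)=\max_{z\in Y_K(v)}\ip{g}{y_v-z}.
\]

\paragraph{The main term.} Let $t\geq0$ and $k\leq K$. Since $\ip{z}{y_v}\geq 1/2$ for all $z\in Y_k(v)$, replacing $g$ with $g+ty_v$ raises $F_k(v,g)$ by at least $t/2$ and lowers $F_k(v,-g)$ by at least $t/2$. Therefore
\begin{equation}
\label{eq:slope}
Z(g+ty_v)\geq Z(g)+Kt \quad\text{for all $g\in\mathbb{R}^d$ and $t\geq 0$.}
\end{equation}
Decompose the Gaussian vector as $g=g'+ty_v$, where $g'$ is orthogonal to $y_v$ and $t$ is a standard normal variable independent of $g'$. For fixed $g'$, inequality~\eqref{eq:slope} confines the values of $t$ with $|Z(g)|\leq\lambda K$ to an interval of length $2\lambda$. No such interval has more Gaussian measure than $[-\lambda,\lambda]$, so $\pr{|Z(g)|>\lambda K}\geq 2\Psi(\lambda)$. Because $Z(-g)=-Z(g)$, we get $\pr{Z(g)>\lambda K}\geq\Psi(\lambda)$.

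\paragraph{The error term.} Every vector $y_v-z$ in the definition of $Q$ has length at most 1. A union bound gives $\pr{Q(g)>\lambda K}\leq|Y_K(v)|e^{-\lambda^2K^2/2}$. We also have $Q(g)\leq\|g\|$, so by~\eqref{eq:chi} the same probability is at most $2^{d/2}e^{-\lambda^2K^2/4}$. The lemma follows, since $s(v)>0$ whenever $Z(g)>\lambda K\geq Q(g)$.
\end{proof}

\subsection{Overview and Approximation Guarantee}
Given a feasible solution of~\eqref{eq:sdp}, let $a_v=\ip{y_0}{y_v}$. We call the solution \emph{$L$-local} if for every $v\in V$ there are at most $L$ nodes $u$ with $|\ip{y_u}{y_v}-a_ua_v|\geq 1/4$. Every solution is $n$-local, and the reader may take $L=n$ until Section~\ref{sec:exp}.

Algorithm~\ref{alg:walk} uses walk scores to order the nodes with $|a_v|\leq\varepsilon$. Each of them only has to avoid the cover with probability $2\varepsilon$, which tends to zero. We can therefore apply Lemma~\ref{lem:score} with $\lambda$ of order $\sqrt{\log\log n}$ instead of a constant. This shortens the walks by the same factor, and is the source of the improved approximation.

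\begin{algorithm}[t]
\caption{$\textsc{WalkCover}(G,y,L)$}
\label{alg:walk}
\begin{algorithmic}
\State \textbf{Input:} an $L$-local feasible solution $y$ of~\eqref{eq:sdp}
\State $K\leftarrow\lceil4\sqrt{\log L/\log\log L}\,\rceil$; $\varepsilon\leftarrow 1/(16K)$
\State $V_0\leftarrow\{v\colon a_v<-\varepsilon\}$; $U\leftarrow\{v\colon|a_v|\leq\varepsilon\}$; $V_1\leftarrow\{v\colon a_v>\varepsilon\}$
\State Compute walk scores~\eqref{eq:score} in $G[U]$
\State $\pi\leftarrow$ the nodes of $V_0$, then $U$ by decreasing score, then $V_1$
\State Return $\textsc{GreedyCover}(G,\pi)$
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:sdp}
If $L$ exceeds an absolute constant, the cover $\mathcal{C}$ returned by \textsc{WalkCover} satisfies
\begin{equation}
\label{eq:pernode}
\pr{v\in\mathcal{C}}\leq\frac{2}{1+\varepsilon}\cdot\frac{1+a_v}{2}\quad\text{for every $v\in V$,}
\end{equation}
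where $\varepsilon=\Theta(\sqrt{\log\log L/\log L})$. Applied to an optimal solution of~\eqref{eq:sdp} with $L=n$, it is a randomized polynomial-time $\big(2-\Omega(\sqrt{\log\log n/\log n})\big)$-approximation for weighted \vc{}.
\end{theorem}
\begin{proof}
The constraint for an edge $(u,v)$ can be rewritten as
\begin{equation}
\label{eq:edge}
\|y_u+y_v\|^2=2(a_u+a_v).
\end{equation}
In particular $a_u+a_v\geq0$, so all neighbors of $V_0$ lie in $V_1$. If $J\subseteq U$ is the set of nodes with positive score, then $V_0\cup J$ is an independent prefix of $\pi$ and is disjoint from $\mathcal{C}$.

\paragraph{Coherence.} By~\eqref{eq:edge}, every edge $(u,v)$ of $G[U]$ has $\|y_u+y_v\|\leq2\sqrt\varepsilon$. The vectors at the ends of a walk of length two in $G[U]$ are thus at squared distance at most $16\varepsilon$. Consider a walk of length $k\leq K$ from $v$ to $u$ in $G[U]$. If $k$ is even, the triangle inequalities in~\eqref{eq:sdp} give $\|y_v-y_u\|^2\leq8\varepsilon k\leq1$. If $k$ is odd and $u'$ precedes $u$ on the walk, then
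\[
\|y_v+y_u\|^2\leq2\|y_v-y_{u'}\|^2+2\|y_{u'}+y_u\|^2\leq16\varepsilon(k-1)+8\varepsilon\leq1.
\]
Hence the vectors are $K$-coherent on $G[U]$.

\paragraph{Probability of being covered.} Let $v\in U$. Each element of $Y_K(v)$ is $\pm y_u$ for a node $u\in U$ with $|\ip{y_u}{y_v}-a_ua_v|\geq1/2-\varepsilon^2\geq1/4$, and coherence allows only one sign for each $u$. Thus $|Y_K(v)|\leq L$. For $\lambda=\frac12\sqrt{\log\log L}$ we have $\lambda K\geq2\sqrt{\log L}$, so for large $L$, Lemma~\ref{lem:score} gives
\[
\pr{v\in J}\geq\Psi(\lambda)-1/L=(\log L)^{-1/8-o(1)}\geq2\varepsilon.
\]
It follows that $\pr{v\in\mathcal{C}}\leq1-2\varepsilon\leq(1-\varepsilon)/(1+\varepsilon)\leq(1+a_v)/(1+\varepsilon)$, which is~\eqref{eq:pernode}. For $v\in V_0$ the left side of~\eqref{eq:pernode} is zero, and for $v\in V_1$ the right side exceeds 1. Multiplying by $w_v$ and summing bounds the expected cost by $2/(1+\varepsilon)\leq2-\varepsilon$ times the objective value of $y$.
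\end{proof}

Together with the lower bound of~\cite{hmm}, this determines the strength of the relaxation.

\begin{corollary}
\label{cor:gap}
The worst-case integrality gap of~\eqref{eq:sdp} on $n$-node graphs is $2-\Theta(\sqrt{\log\log n/\log n})$.
\end{corollary}

\section{A Fast Primal-Dual Algorithm}
Program~\eqref{eq:sdp} has $\Theta(n^3)$ constraints, and \textsc{WalkCover} uses the triangle inequalities only to get coherent vectors. In this section we search for such vectors directly, in a dimension $d$ of our choice.

\begin{theorem}
\label{thm:fast}
For every integer $d$ with $\log\log n\leq d\leq\log n$, \textsc{FastWalkCover} (Algorithm~\ref{alg:fast}) runs in $9^d(m+n)\log^{O(1)}n$ time and returns a vertex cover of expected weight at most
\[
\left(2-c\,\frac{\sqrt{d\log\log n}}{\log n}\right)\opt,
\]
where $c>0$ is an absolute constant.
\end{theorem}

Choosing $d=\lfloor\frac\eta3\log n\rfloor$ and $d=\lceil\log n/\sqrt{\log\log n}\,\rceil$ gives the following two guarantees.

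\begin{corollary}
\label{cor:fast}
For every fixed $\eta\in(0,1]$, weighted \vc{} has a randomized approximation algorithm with factor $2-\Omega(\sqrt{\eta\log\log n/\log n})$ and runtime $O((m+n)n^\eta)$. It also has one with factor $2-\Omega((\log\log n)^{1/4}/\sqrt{\log n})$ and runtime $(m+n)^{1+o(1)}$.
\end{corollary}

\subsection{Overview and Approximation Guarantee}
The algorithm has two subroutines, whose proofs are given in the following subsections. The first is an approximate version of the Nemhauser--Trotter step, obtained by a standard argument about short augmenting paths.

\begin{lemma}
\label{lem:half}
For every integer $q\geq1$, a feasible LP solution $x\in\{0,\frac12,1\}^V$ with $\sum_vw_vx_v\leq(1+1/q)\opt$ can be found in $O(q^2(m+n))$ time.
\end{lemma}

The second either finds coherent vectors on half of the weight of a graph, or finds node weights $\ell$ of which every cover must pay noticeably more than half.

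\begin{lemma}
\label{lem:dichotomy}
Let $U\subseteq V$ be nonempty, let $1\leq K\leq\log n$ and $128\leq d\leq\log n$ be integers, and set $\gamma=d/(2^{15}K\log n)$. In $9^d(m+n)\log^{O(1)}n$ time, \textsc{CohereOrCertify} (Algorithm~\ref{alg:coc}) returns one of the following:
\begin{itemize}
\item[(a)] a set $U'\subseteq U$ with $w(U')\geq w(U)/2$, and unit vectors in $\mathbb{R}^d$ that are $K$-coherent on $G[U']$;
\item[(b)] weights $\ell$ on $U$ with $0\leq\ell_v\leq w_v/2$.
\end{itemize}
With probability at least $1-1/n$, either the output is of type (a), or
\begin{equation}
\label{eq:cert}
2\ell(C)-\ell(U)\geq\gamma\, w(U)/8\quad\text{for every vertex cover $C$ of $G[U]$.}
\end{equation}
\end{lemma}

In case (a) we order nodes by walk score. In case (b) we make a local-ratio step~\cite{bye85} and run \textsc{NeighborCover} with weights $w-\ell$, where $\ell$ is extended by zero outside $U$.

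\begin{algorithm}[t]
\caption{$\textsc{FastWalkCover}(G,w,d)$}
\label{alg:fast}
\begin{algorithmic}
\State $K\leftarrow\lceil6\sqrt{d/\log\log n}\,\rceil$; $p\leftarrow(\log n)^{-1/4}$
\State $x\leftarrow$ solution from Lemma~\ref{lem:half} with $q=\lceil4/p\rceil$; $W\leftarrow\sum_vw_vx_v$
\State $V_0\leftarrow\{v\colon x_v=0\}$; $U\leftarrow\{v\colon x_v=\frac12\}$; $V_1\leftarrow\{v\colon x_v=1\}$
\If{$w(U)\leq W$}
\State Return $\textsc{GreedyCover}(G,\pi)$ for any $\pi$ that begins with $V_0$
\EndIf
\State Run $\textsc{CohereOrCertify}(G[U],w,K,d)$
\If{it returns coherent vectors on $G[U']$}
\State Compute walk scores~\eqref{eq:score} in $G[U']$
\State $\pi\leftarrow$ the nodes of $V_0$, then $U'$ by decreasing score, then all others
\State Return $\textsc{GreedyCover}(G,\pi)$
\Else
\State Return $\textsc{NeighborCover}(G,w-\ell)$
\EndIf
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
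For large $n$, the parameters meet the conditions of Lemma~\ref{lem:dichotomy}, whose runtime dominates the other steps. Since $6\leq K/\sqrt{d/\log\log n}\leq7$, we have $\gamma=\Theta(\sqrt{d\log\log n}/\log n)$, and so $\gamma\leq p\leq1$. All neighbors of $V_0$ lie in $V_1$, and $V_1\cup U$ is a cover. Therefore
\[
\opt/2\leq W=w(V_1)+w(U)/2\leq(1+p/4)\opt.
\]
If $w(U)\leq W$, the output has weight at most $w(V_1)+w(U)\leq\frac32W\leq\frac{15}{8}\opt$. We may thus assume that $w(U)>W\geq\opt/2$.

\paragraph{Expected cost with coherent vectors.} Apply Lemma~\ref{lem:score} with $\lambda=\frac12\sqrt{\log\log n}$. Then $\lambda K\geq3\sqrt d$, so $2^{d/2}e^{-\lambda^2K^2/4}\leq e^{-d}\leq1/\log n$. Each node of $U'$ has positive score with probability at least $\Psi(\lambda)-1/\log n\geq p$. These nodes and $V_0$ form an independent prefix of $\pi$, so the expected cost is at most
\[
w(V_1)+w(U)-p\,w(U)/2\leq(2-p)W\leq(2-p/2)\opt.
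\]

\paragraph{Expected cost with modified weights.} Let $C^*$ be an optimal cover for $w$. Applying Theorem~\ref{thm:veldt} to the positive weights $w-\ell$ shows that, given $\ell$, the expected cost is at most
\[
\ell(U)+2\big(w(C^*)-\ell(C^*)\big)=2\,\opt-\big(2\ell(C^*\cap U)-\ell(U)\big).
\]
If~\eqref{eq:cert} holds, this is at most $(2-\gamma/16)\opt$. Otherwise it is still at most $2\,\opt+w(U)/2\leq4\,\opt$. Combining all outcomes, the expected cost is at most $(2-\gamma/16+4/n)\opt\leq(2-\gamma/32)\opt$.
\end{proof}

\subsection{Finding a Half-Integral Solution}
\begin{proof}[Proof of Lemma~\ref{lem:half}]
Form a network with a source, a sink, and two copies $v,v'$ of each node. There are arcs of capacity $w_v$ from the source to $v$ and from $v'$ to the sink. Each edge $(u,v)$ gives two \emph{middle} arcs $u\to v'$ and $v\to u'$ of infinite capacity. A cover $C$ defines a cut of capacity $2w(C)$, so every flow has value at most $2\,\opt$.

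Run Dinic's algorithm~\cite{dinic} until the residual distance from the source to the sink exceeds $2q+1$. This takes $O(q)$ blocking flows in networks of depth $O(q)$, each found in $O(q(m+n))$ time. Let $\mu$ be the value of the resulting flow. For $1\leq j\leq q$, let $S_j$ be the set of nodes at residual distance at most $2j$ from the source.

Reachable unprimed nodes have odd distance, so no middle arc leaves $S_j$. The source arcs and sink arcs that leave $S_j$ are saturated. The capacity of $S_j$ is therefore $\mu$ plus the flow on middle arcs entering $S_j$. If such an arc $u\to v'$ carries flow, its reverse is a residual arc, and so $v'$ has distance exactly $2j$. Each arc with flow thus enters at most one $S_j$. Since the middle arcs carry $\mu$ in total, some $S_j$ has capacity at most $(1+1/q)\mu$.

For this $j$, set $x_v=\frac12(\mathbf{1}[v\notin S_j]+\mathbf{1}[v'\in S_j])$. This is feasible because no middle arc leaves $S_j$, and its cost is half the capacity of $S_j$.
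\end{proof}

\subsection{Packing Incoherent Walks}
For a walk $P$ of length $k\geq1$, let $\sigma_P=(-1)^k$, and let $\deg_P(v)$ count the edges of $P$ incident to $v$, with multiplicity. A \emph{packing} assigns values $f_P>0$ to a collection of walks so that the \emph{load} $\sum_Pf_P\deg_P(v)$ of each node $v$ is at most $w_v$. A node is \emph{saturated} if its load equals $w_v$.

\begin{lemma}
\label{lem:pack}
Given unit vectors $y_v\in\mathbb{R}^d$ on a set $R\subseteq V$ and an integer $K\geq1$, one can find in $O(9^ddK^2(m+n))$ time a packing of at most $n$ walks in $G[R]$ with these properties:
\begin{itemize}
\item each walk $P$ has length at most $K$, and its ends $u,v$ satisfy $\|y_u-\sigma_Py_v\|>1/2$;
\item the vectors are $K$-coherent on the subgraph induced by the unsaturated nodes of $R$.
\end{itemize}
\end{lemma}
\begin{proof}
Greedily select a maximal subset $\mathcal{N}$ of the vectors with pairwise distances greater than $1/4$. The balls of radius $1/8$ around its points are disjoint and lie in a ball of radius $9/8$, so $|\mathcal{N}|\leq9^d$. For $z\in\mathcal{N}$ and $1\leq k\leq K$, say that a walk from $u$ to $v$ has \emph{type} $(z,k)$ if its length is $k$,
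\[
\|y_u-z\|\leq1/4,\qquad\text{and}\qquad\|(-1)^ky_v-z\|>3/4.
\]
Every walk $P$ that has a type satisfies $\|y_u-\sigma_Py_v\|>1/2$. Conversely, every walk of length at most $K$ with $\|y_u-\sigma_Py_v\|>1$ has a type.

We process the types one at a time. While some walk of the current type uses only unsaturated nodes, we add it with the largest value that the weights allow. Each addition saturates a new node, so there are at most $n$ walks. At the end no walk on unsaturated nodes has a type, which proves coherence.

To process type $(z,k)$, mark the allowed start and end nodes in $O(dn)$ time. Then use depth-first search in the layered graph with $k+1$ copies of $R$, where consecutive copies are joined according to $E$. A copy of a node is discarded for the rest of this type once the node is saturated or the search retreats from it. Each search costs $O(k)$ plus the number of nodes and arcs that it discards, so all searches for the type take $O(k(m+n))$ time.
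\end{proof}

\subsection{Finding Coherent Vectors or Modified Weights}
We now prove Lemma~\ref{lem:dichotomy}. Its statement is invariant under scaling, so assume $w(U)=1$. Matrices are indexed by $U$, $e_v$ is a standard basis vector, and $M\bullet X=\tr(MX)$. For a walk $P$ from $u$ to $v$, define
\[
b_P=\frac{e_u}{\sqrt{w_u}}-\sigma_P\frac{e_v}{\sqrt{w_v}}.
\]
Each round of Algorithm~\ref{alg:coc} proposes vectors and packs incoherent walks. If little weight becomes saturated, we have output (a). Otherwise the walks give a matrix $M_t$ that is used to adjust the vectors. If this happens for long enough, the average load gives output (b).

Set $\beta=\gamma/32$ and $T=\lceil256\gamma^{-2}\log n\rceil$. Let $\phi$ be a Taylor polynomial of $e^{-s}$ such that
\begin{equation}
\label{eq:taylor}
|\phi(s)e^{s}-1|\leq\gamma/100\quad\text{for $|s|\leq\beta T$.}
\end{equation}
For degree $j-1$, the left side is at most $e^{2\beta T}(e\beta T/j)^j$, so degree $O(\beta T+\log(1/\gamma))$ suffices. Round $t$ works with the matrices $A_t=\sum_{i<t}M_i$ and $B=\phi(\beta A_t/2)$. It also needs estimates $\nu_v$ such that
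\begin{equation}
\label{eq:jl}
\tfrac12\|Be_v\|^2\leq\nu_v\leq\|Be_v\|^2\quad\text{for all $v\in U$.}
\end{equation}
By the Johnson--Lindenstrauss lemma~\cite{jl}, multiplying $B$ by a Gaussian matrix with $O(\log n)$ rows and rescaling the squared column norms gives such estimates with probability at least $1-n^{-2}$.

\begin{algorithm}[t]
\caption{$\textsc{CohereOrCertify}(G[U],w,K,d)$, with weights scaled so that $w(U)=1$}
\label{alg:coc}
\begin{algorithmic}
\For{$t=1$ to $T$}
\State $B\leftarrow\phi(\beta A_t/2)$ {\tt // never formed explicitly}
\State Compute estimates $\nu_v$ as in~\eqref{eq:jl}; $S\leftarrow\{v\in U\colon\nu_v<\frac14w_v\sum_u\nu_u\}$
\If{$w(S)\geq1/8$} {\tt // too many short vectors}
\State $M_t\leftarrow w(S)I-\sum_{v\in S}e_ve_v^\top$; $\ell^t\leftarrow0$
\Else
\State Draw a standard Gaussian $\Gamma\in\mathbb{R}^{d\times U}$; $R\leftarrow\{v\in U\setminus S\colon\|\Gamma Be_v\|^2\geq d\nu_v/2\}$
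\State Redraw until $w(R)\geq3/4$; after $\lceil2\log_2n\rceil$ failed draws, return $\ell=0$
\State For $v\in R$, set $y_v\leftarrow\Gamma Be_v/\|\Gamma Be_v\|$
\State Apply Lemma~\ref{lem:pack} to get values $f_P$, loads $\ell^t$, and unsaturated nodes $U'\subseteq R$
\If{$w(U')\geq1/2$}
\State Return $U'$ and $\{y_v\}_{v\in U'}$
\EndIf
\State $M_t\leftarrow\sum_Pf_P\,b_Pb_P^\top$
\EndIf
\EndFor
\State Return $\ell=\frac1{2T}\sum_{t=1}^T\ell^t$
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:dichotomy}]
By Lemma~\ref{lem:pack}, the output always has the form (a) or (b). Every $M_t$ is symmetric with spectral norm at most 2. This is clear in the diagonal case. In the other case, a walk with ends $u,v$ has $b_Pb_P^\top\preceq2(e_ue_u^\top/w_u+e_ve_v^\top/w_v)$, and a node $v$ occurs as an end of $P$ at most $\deg_P(v)$ times. The load bound then gives $0\preceq M_t\preceq2I$. In particular,~\eqref{eq:taylor} applies to all eigenvalues of $\beta A_t/2$. In round $t$, define
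\[
X_t=\frac{B^2}{\tr B^2}\qquad\text{and}\qquad h_v=\frac{Be_v}{\sqrt{w_v\tr B^2}}.
\]
Then $(X_t)_{vv}=w_v\|h_v\|^2$, and $b_P^\top X_tb_P=\|h_u-\sigma_Ph_v\|^2$ for a walk $P$ from $u$ to $v$.

\paragraph{Failure probability.} Call a round \emph{good} if~\eqref{eq:jl} holds, the limit on draws does not cause a return, and every $\Gamma$ drawn in the round satisfies
\begin{equation}
\label{eq:stretch}
\|\Gamma(h_u\pm h_v)\|^2\leq24\log n\cdot\|h_u\pm h_v\|^2\quad\text{for all $u,v\in U$.}
\end{equation}
Condition on the earlier rounds. By~\eqref{eq:chi} and $d\leq\log n$, each inequality in~\eqref{eq:stretch} fails with probability at most $n^{-5}$. Thus all of them hold for all draws with probability at least $1-n^{-2}$. If~\eqref{eq:jl} holds, then by~\eqref{eq:chi} a node outside $S$ is left out of $R$ with probability at most $8/d\leq1/16$. By Markov's inequality, these nodes weigh at most $1/8$ with probability at least $1/2$, and in that case $w(R)\geq3/4$. All draws therefore fail with probability at most $n^{-2}$. In total, every executed round is good with probability at least $1-3Tn^{-2}\geq1-1/n$. Assume that this happens and that the output is not of type (a), so that all $T$ rounds are completed. We must prove~\eqref{eq:cert}.

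\paragraph{Progress in each round.} We claim that $M_t\bullet X_t\geq\gamma$. By~\eqref{eq:jl}, the ratio $\nu_v/(w_v\sum_u\nu_u)$ is within a factor 2 of $\|h_v\|^2$. Hence $\|h_v\|^2<1/2$ for $v\in S$, and $\|h_v\|^2\geq1/8$ for $v\notin S$. If $w(S)\geq1/8$, then
\[
M_t\bullet X_t=w(S)-\sum_{v\in S}w_v\|h_v\|^2\geq1/16\geq\gamma.
\]
Otherwise, each $v\in R$ has $\|\Gamma h_v\|^2\geq\frac d4\|h_v\|^2\geq d/32$. Unit vectors $y,y'$ satisfy $\|ay-by'\|^2=(a-b)^2+ab\|y-y'\|^2$ for all scalars $a,b$. A packed walk $P$ from $u$ to $v$ therefore has
\[
\|\Gamma(h_u-\sigma_Ph_v)\|^2\geq\|\Gamma h_u\|\,\|\Gamma h_v\|\,\|y_u-\sigma_Py_v\|^2\geq d/128,
\]
and~\eqref{eq:stretch} gives $b_P^\top X_tb_P\geq d/(3072\log n)$. The saturated nodes weigh $w(R)-w(U')>1/4$, while the total load is at most $2K\sum_Pf_P$. Thus $\sum_Pf_P\geq1/(8K)$ and $M_t\bullet X_t\geq d/(24576K\log n)\geq\gamma$.

\paragraph{Eigenvalue bound.} This step is the usual analysis of matrix multiplicative weights~\cite{ak}. Let $X_t^*=e^{-\beta A_t}/\tr e^{-\beta A_t}$. The matrices $X_t$ and $X_t^*$ share an eigenbasis, and by~\eqref{eq:taylor} the ratio of corresponding eigenvalues lies in $[1-\gamma/8,1+\gamma/8]$. Their difference has trace norm at most $\gamma/8$, so $M_t\bullet X_t^*\geq3\gamma/4$. Since $e^{-s}\leq1-s+s^2$ for $|s|\leq1$, we have $e^{-\beta M_t}\preceq(1+4\beta^2)I-\beta M_t$. The Golden--Thompson inequality $\tr e^{A+A'}\leq\tr(e^Ae^{A'})$ now gives
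\[
\tr e^{-\beta A_{t+1}}\leq\big(1+4\beta^2-\beta M_t\bullet X_t^*\big)\tr e^{-\beta A_t}\leq e^{-5\beta\gamma/8}\tr e^{-\beta A_t}.
\]
The trace starts at $|U|\leq n$, so the smallest eigenvalue of $A_{T+1}$ is at least
\begin{equation}
\label{eq:eig}
\frac{5\gamma T}{8}-\frac{\log n}{\beta}\geq\frac{\gamma T}{2}.
\end{equation}

\paragraph{Lower bound for covers.} Let $C$ be a vertex cover of $G[U]$. Set $\alpha_v=1$ for $v\in C$ and $\alpha_v=-1$ otherwise, so that $\alpha_u+\alpha_v\geq0$ on every edge. For a walk $P=(v_0,\ldots,v_k)$,
\[
|\alpha_{v_0}-\sigma_P\alpha_{v_k}|=\Big|\sum_{i=1}^k(-1)^{i-1}(\alpha_{v_{i-1}}+\alpha_{v_i})\Big|\leq\sum_{i=1}^k(\alpha_{v_{i-1}}+\alpha_{v_i})=\sum_{v\in U}\deg_P(v)\alpha_v.
\]
Let $\xi$ be the unit vector with entries $\alpha_v\sqrt{w_v}$. The left side above is $|b_P^\top\xi|$ and equals 0 or 2, so $(b_P^\top\xi)^2\leq2\sum_v\deg_P(v)\alpha_v$. In a round that packs walks, this gives
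\[
\xi^\top M_t\xi\leq2\sum_{v\in U}\ell^t_v\alpha_v=2\big(2\ell^t(C)-\ell^t(U)\big).
\]
In all other rounds both sides are zero. Summing over $t$ and using~\eqref{eq:eig}, we obtain
\[
\gamma T/2\leq\xi^\top A_{T+1}\xi\leq4T\big(2\ell(C)-\ell(U)\big),
\]
which is~\eqref{eq:cert}.

\paragraph{Runtime.} The quantities $K$, $d$, $T$, and the degree of $\phi$ are all $\log^{O(1)}n$. Each $M_t$ has $O(n)$ nonzero entries, so multiplying $B$ by a vector takes $n\log^{O(1)}n$ time. A round needs $O(\log^2n)$ such products to compute the estimates $\nu_v$ and the matrices $\Gamma B$, and it calls Lemma~\ref{lem:pack} at most once. The total is $9^d(m+n)\log^{O(1)}n$.
\end{proof}

\section{Better Approximations in Exponential Time}
\label{sec:exp}
Bansal et al.~\cite{bansal} gave a $(2-\Omega(1/r))$-approximation for \vc{} in time $\exp(n/r^r)n^{O(1)}$, and Manurangsi and Trevisan~\cite{mt} reduced this to $\exp(n/2^{r^2})n^{O(1)}$. The latter authors condition a sum-of-squares solution until nodes have few strong correlations, and then round it with the structure theorem. We keep their conditioning step and round with \textsc{WalkCover}. In this section the weights are integers with $n^{O(1)}$ bits.

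\begin{corollary}
\label{cor:exp}
For every $r$ larger than an absolute constant, possibly depending on $n$, weighted \vc{} has a randomized $(2-\Omega(1/r))$-approximation that runs in time $\exp(O(n/r^{r^2}))n^{O(1)}$.
\end{corollary}
\begin{proof}
We use two standard facts about pseudo-expectations $\tilde{\mathbb{E}}$ over variables $\alpha_v\in\{-1,1\}$ (see~\cite[Section 3]{mt}). First, one of degree $D$ that satisfies a given polynomial-size system of quadratic constraints can be found, if it exists, in time $(en/D)^{O(D)}n^{O(1)}$. Second, conditioning on a value of $\alpha_v$ that has positive pseudo-probability preserves the constraints and lowers the degree by at most two.

Let $L=\lceil r^{2r^2}\rceil$, so that $\sqrt{\log\log L/\log L}=\Theta(1/r)$. If $L\geq n$, Theorem~\ref{thm:sdp} already gives the result. Otherwise set $D=2\lceil16n/L\rceil+6$ and consider the constraints
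\[
(1-\alpha_u)(1-\alpha_v)=0\ \text{ for $(u,v)\in E$},\qquad\sum_{v\in V}w_v(1+\alpha_v)/2\leq\tau.
\]
Binary search finds a value $\tau\leq\opt$ and a degree-$D$ pseudo-expectation that satisfies them.

Suppose that some $v$ has more than $L$ nodes $u$ with $|\mathrm{Cov}(\alpha_u,\alpha_v)|\geq1/4$, where moments are taken under $\tilde{\mathbb{E}}$. Then $0<\mathrm{Var}(\alpha_v)\leq1$. On average over the two values of $\alpha_v$, weighted by their pseudo-probabilities, conditioning lowers $\sum_u\mathrm{Var}(\alpha_u)$ by
\[
\sum_{u\in V}\frac{\mathrm{Cov}(\alpha_u,\alpha_v)^2}{\mathrm{Var}(\alpha_v)}>\frac{L}{16}.
\]
We condition on the value with the larger decrease and repeat. The sum of variances stays in $[0,n]$, so this stops after at most $16n/L$ steps, with degree at least six remaining.

Take vectors $y_i$ with $\ip{y_i}{y_j}=\tilde{\mathbb{E}}[\alpha_i\alpha_j]$, where $\alpha_0=1$. They satisfy the triangle inequalities, because on $\pm1$ values the product $(\alpha_i-\alpha_j)(\alpha_k-\alpha_j)$ equals a quarter of its own square. They therefore form an $L$-local solution of~\eqref{eq:sdp} with value at most $\opt$, and Theorem~\ref{thm:sdp} rounds it with factor $2-\Omega(1/r)$. The runtime is $\exp(O((n/L)\log L))n^{O(1)}$, and $(n/L)\log L\leq n/\sqrt L\leq n/r^{r^2}$.
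\end{proof}

\section{Conclusions and Discussion}
We have shown that a greedy maximal independent set, grown in a suitable random order, leaves a vertex cover within a factor $2-\Omega(\sqrt{\log\log n/\log n})$ of the optimum. Up to the constant in the second term, no analysis that compares against relaxation~\eqref{eq:sdp} can do better. This does not rule out better polynomial-time algorithms, and we do not know whether a constant number of sum-of-squares levels can improve the factor. Our constants are also very small, so the gain over \textsc{NeighborCover} is only asymptotic.

A second open question is whether the full guarantee can be reached in near-linear time. With runtime $(m+n)\log^{O(1)}n$, Theorem~\ref{thm:fast} gives only $2-\Omega(\log\log n/\log n)$. The sole obstacle is the factor $9^d$ in Lemma~\ref{lem:pack}, and a packing routine with polynomial dependence on $d$ would remove it. Finally, walk scores rely on the fact that leaving one endpoint of an edge out of the cover forces the other one in. It would be interesting to know whether any comparable improvement is possible for hypergraph \vc{}.

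\end{document}
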